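\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\g{\mathfrak{g}}
\newcommand\n{\mathfrak{n}}
\newcommand\cE{\mathcal{E}}
\newcommand\cY{\mathcal{Y}}
\newcommand\hel{\mathsf{h}}

\begin{document}
\title[Exceptional sets without exponential mixing]{Exceptional sets in homogeneous spaces without exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
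\keywords{Homogeneous dynamics, Hausdorff dimension, Open dynamics, Entropy}
\subjclass[2020]{Primary: 37A17, Secondary: 11K55, 37C45}

\begin{abstract}
For an ergodic diagonalizable flow on a finite volume homogeneous space $X=G/\Gamma$, we estimate the codimension of the set of points whose orbit never enters a given ball of radius $r$. Assuming neither compactness nor mixing, we bound it from below by the bottom of the spectrum of an explicit Schr\"odinger operator. When $G$ is perfect we show that the codimension has exact order
$$r^{\dim X-1},$$
and we obtain a stronger form of a conjecture of Kadyrov for these groups. We also disprove the conjecture in general. For a family of torus extensions of geodesic flows we determine the size of the codimension, and it can be arbitrarily small.
\end{abstract}

\maketitle

\section{Introduction}
A basic question in open dynamics asks how much dimension is lost when orbits are forbidden to enter a small hole. We consider it for homogeneous flows. Let $G$ be a connected Lie group of dimension $m$ with Lie algebra $\g$, let $\Gamma$ be a lattice in $G$, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. Let $g_t=\exp(tZ)$ be \emph{diagonalizable}, by which we always mean that $\ad Z$ is nonzero and diagonalizable over $\R$. Balls $B(x_0,r)$ in $X$ are open and refer to a right invariant Riemannian metric on $G$. We study the Hausdorff and packing dimensions, $\dim_H\le \dim_P$, of
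$$E(x_0,r):=\{x\in X: g_tx\notin B(x_0,r)\text{ for all }t\ge0\}.$$

Kadyrov \cite{Kad} proved that if $X$ is compact and the flow has an exponential mixing property called (EM), then for small $r$
\begin{equation}\label{eqn:kad}
\dim_H E(x_0,r)\le m-c\,\frac{r^m}{\log(1/r)}.
\end{equation}
He conjectured \cite[Conjecture~1.3]{Kad} that for arbitrary $G$ and $\Gamma$, if $\mu$ is the unique measure of maximal entropy, then there is $c>0$ such that
\begin{equation}\label{eqn:conj}
\dim_H E(x_0,r)\le m-c\,\mu(B(x_0,r))
\end{equation}
for every \emph{embedded} ball, that is, whenever $g\mapsto gx_0$ is injective on the ball of radius $r$ about the identity.

Our estimates are expressed through the following quantity. Let $\n$ be the smallest ideal of $\g$ containing $Z$, and let $N$ be the corresponding connected subgroup, with its own Lie group topology. Write $dn$ for its Haar measure and $|n|$ for the distance from $n$ to the identity inside $N$. For an orthonormal basis $(Y_i)$ of $\n$ and $f\in L^2(X)$, put $\cE(f)=\sum_i\|Y_if\|_2^2\in[0,\infty]$.

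\begin{mydef}
For $x_0\in X$ and $r>0$, let
$$V_r(x)=\frac1r\int_{|n|\le1}1_{B(x_0,r)}(nx)\,dn,\qquad
\Lambda(x_0,r)=\inf_{\|f\|_2=1}\Big(\cE(f)+\int_XV_rf^2\,d\mu\Big).$$
\end{mydef}

Thus $\Lambda(x_0,r)$ is the bottom of the spectrum of $-\sum_iY_i^2+V_r$. Our first result holds for all $G$ and $\Gamma$.

\begin{thm}\label{thm:A}
Assume that the flow is ergodic. There is $c>0$ such that for all $x_0\in X$ and $0<r\le1$,
$$\dim_P E(x_0,r)\le m-c\,\Lambda(x_0,r/8).$$
\end{thm}

A purely algebraic condition makes this bound explicit and optimal.

\begin{thm}\label{thm:B}
Assume that the flow is ergodic and that $\g=[\g,\g]+\R Z$. There is $c>0$ such that for every embedded ball $B(x_0,r)$,
$$\dim_P E(x_0,r)\le m-c\,r^{m-1}.$$
Conversely, for every compact $\Omega\subset X$ there is $C>0$ such that
$$\dim_H E(x_0,r)\ge m-C\,r^{m-1}\qquad\text{for }x_0\in\Omega\text{ and }0<r\le 1/C.$$
\end{thm}

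A unique measure of maximal entropy is ergodic. So Theorem~\ref{thm:B} proves \eqref{eqn:conj}, with a power of $r$ to spare, for every lattice in every perfect Lie group. This includes all semisimple groups, with compact factors and reducible lattices allowed. Property (EM) forces the flow to be ergodic and $G$ to be perfect (Remark~\ref{rem:EM}), so Theorem~\ref{thm:B} also contains \eqref{eqn:kad}.

Without the algebraic condition the conjecture fails. Let $S=\mathrm{PSL}_2(\R)$, and let $\Gamma_0\subset S$ be the fundamental group of a closed hyperbolic surface $\Sigma$. Let $\iota:\Gamma_0\to\Z$ be the intersection number with a nonseparating simple closed geodesic, and let $\alpha\in\T^d$ generate a dense subgroup. Put
\begin{equation}\label{eqn:example}
\begin{gathered}
G=S\times\T^d,\qquad \Gamma=\{(\gamma,\iota(\gamma)\alpha):\gamma\in\Gamma_0\},\\
g_t=\big(\mathrm{diag}(e^{t/2},e^{-t/2}),0\big),
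\end{gathered}
\end{equation}
with a product metric. Here $m=d+3$. Let $D(r)$ be the least $D$ such that $\{\alpha,2\alpha,\dots,D\alpha\}$ meets every ball of radius $r$ in $\T^d$.

\begin{thm}\label{thm:C}
The flow \eqref{eqn:example} is mixing, and $\mu$ is its unique measure of maximal entropy. There are $c,C>0$ such that for all $x_0\in X$ and all small $r$,
$$c\min\{r^{m-1},D(r/32)^{-2}\}\le m-\dim_HE(x_0,r)\le C\min\{r^{m-1},D(4r)^{-2}\}.$$
\end{thm}

\begin{cor}\label{cor:false}
The flow \eqref{eqn:example} satisfies \eqref{eqn:conj} if and only if $D(r)=O(r^{-m/2})$. For $d\ge4$, both \eqref{eqn:kad} and \eqref{eqn:conj} fail for every $\alpha$, every $x_0$ and all small $r$. For $d=1$ and any positive function $\omega$, there is $\alpha$ such that $\dim_HE(x_0,r)\ge m-\omega(r)$ along a sequence $r\to0$.
\end{cor}

So Theorem~\ref{thm:A} is sharp, up to constants, in the settings of both Theorem~\ref{thm:B} and Theorem~\ref{thm:C}. We do not claim that it is sharp for every flow.

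The proof of \eqref{eqn:kad} follows Broderick and Kleinbock \cite{BK}. Kleinbock and Mirzadeh \cite{KM1} extended it to holes with compact complement, still with exponential mixing and a logarithmic loss. For noncompact $X$, positivity of the codimension was proved in real rank one in \cite{EKP}, for certain flows on the space of lattices, with effective bounds, in \cite{KM2}, and for irreducible semisimple quotients in \cite{KM3}. The papers \cite{KM1,KM3} allow $\ad Z$ to have complex eigenvalues, which we do not. Exact asymptotics were found for conformal repellers in \cite{FP} and for badly approximable matrices in \cite{Sim}. Diophantine effects on hitting times in toral skew products were observed in \cite{GRS}.

We replace mixing by the principle that nearly maximal entropy forces near invariance under horospherical subgroups; see \cite{EL} for the exact version and \cite{Ruh} for an effective one. The quantity $\Lambda$ is modelled on the variational formula of Donsker and Varadhan \cite{DV}. In \S\ref{sec:aux} we prove a form of the entropy principle that loses no logarithm and needs no compactness. The three theorems are proved in \S\ref{sec:A}, \S\ref{sec:B} and \S\ref{sec:C}.

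\section{Auxiliary results}\label{sec:aux}

From now on the flow is ergodic. Unless indicated otherwise, implied constants depend only on $G,\Gamma,Z$ and the metric. We rescale time so that the largest eigenvalue of $\ad Z$ is $\log2$; it is positive because $G$ is unimodular.

Let $\g_\lambda$ be the eigenspaces of $\ad Z$. Let $\cY$ consist of $\pm Z$ and the unit vectors of the spaces $\g_\lambda$ with $\lambda\ne0$. Then
\begin{equation}\label{eqn:n}
\n=\R Z+\sum_{\lambda\ne0}\big(\g_\lambda+[\g_\lambda,\g_{-\lambda}]\big).
\end{equation}
In particular $\cY$ generates $\n$, so every $n\in N$ is a product of $O(1+|n|)$ elements $\exp(sY)$ with $Y\in\cY$ and $0<s\le1$. The group $N$ is unimodular, because $\n$ is an ideal of $\g$. Integration along a path gives
\begin{equation}\label{eqn:path}
\|f\circ n-f\|_2\le|n|\,\cE(f)^{1/2}.
\end{equation}

We write $\langle\psi,F\rangle=\int\psi F\,d\mu$, and we define the thickening of $\psi$ by $\psi^\epsilon(x)=\sup_{B(x,\epsilon)}\psi$. A \emph{density} is a bounded Borel function $F\ge0$ on $X$ with integral $1$. We put
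$$\Ent F=\int F\log F\,d\mu\ge0,\qquad \hel(F,F')=\|\sqrt F-\sqrt{F'}\|_2 .$$
The function $\hel^2$ is jointly convex and is at most $\|F-F'\|_1$. If $0\le\psi\le M$, the triangle inequality in $L^2$ gives
\begin{equation}\label{eqn:hel}
\big|\langle\psi,F\rangle^{1/2}-\langle\psi,F'\rangle^{1/2}\big|\le\sqrt M\,\hel(F,F').
\end{equation}

Once $Y\in\cY$ is fixed, we use the following commuting operators on functions on $X$ or on $N$:
$$\tau_sF(x)=F(\exp(sY)x),\quad A_s=\frac1s\int_0^s\tau_\sigma\,d\sigma,\quad A_s^*=\tau_{-s}A_s,\quad K_s=A_s^*A_s.$$
We identify $Y$ with the generator of $\tau_s$. Note that
\begin{equation}\label{eqn:double}
A_{2s}=\tfrac12(1+\tau_s)A_s,\qquad K_{2s}=\tfrac14(2+\tau_s+\tau_{-s})K_s.
\end{equation}

\begin{mydef}
A density $F$ is \emph{$\delta$-balanced} if $\hel(A_sF,\tau_sA_sF)^2\le\delta$ for all $Y\in\cY$ and $0<s\le1$.
\end{mydef}

\begin{lem}\label{lem:entropy}
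For every density $F_0$ and every $T>0$, the density $F=\frac1T\int_0^TF_0\circ g_{-t}\,dt$ is $\delta$-balanced with $\delta\ll(1+\Ent F_0)/T$.
\end{lem}

\begin{proof}
For $Y=\pm Z$ we have $\hel(A_sF,\tau_sA_sF)^2\le\|F-\tau_sF\|_1\le2/T$. Now let $Y\in\g_\lambda$ with $\lambda\ne0$, and put $\theta(s)=\hel(A_sF_0,\tau_sA_sF_0)^2$. For $a,b\ge0$ and $c=(a+b)/2$, the inequality $a\log(a/c)-a+c\ge(\sqrt a-\sqrt c)^2$ gives
$$\tfrac12(a\log a+b\log b)-c\log c\ge\tfrac14(\sqrt a-\sqrt b)^2.$$
By \eqref{eqn:double} it follows that $\theta(s)\le4(\Ent A_sF_0-\Ent A_{2s}F_0)$. By Jensen's inequality these entropies lie in $[0,\Ent F_0]$. So $\sum_{j\in\Z}\theta(2^js)\le4\Ent F_0$ for every $s>0$, and hence $\int_0^\infty\theta(s)\,ds/s\le4\Ent F_0$. Finally, $\tau_s(F_0\circ g_{-t})=(\tau_{se^{-\lambda t}}F_0)\circ g_{-t}$, so convexity gives
$$\hel(A_sF,\tau_sA_sF)^2\le\frac1T\int_0^T\theta(se^{-\lambda t})\,dt\le\frac{4\Ent F_0}{|\lambda|T}.$$
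This proves the lemma.
\end{proof}

A balanced density is nearly invariant under $N$ in two senses. The first applies at any resolution $\epsilon$ and costs a logarithm.

\begin{lem}\label{lem:move}
Let $F$ be $\delta$-balanced, $0\le\psi\le M$, $n\in N$ and $0<\epsilon<1/2$. Then
$$\langle\psi\circ n,F\rangle\le2\langle\psi^\epsilon,F\rangle+O\big(M\delta(1+|n|)^4\log^2(1/\epsilon)\big).$$
\end{lem}

\begin{proof}
First let $u=\exp(sY)$ with $Y\in\cY$ and $0<s\le1$. Choose $\sigma=2^{-J}s$ with $\sigma|Y|<\epsilon$ and $0\le J\ll\log(1/\epsilon)$. By \eqref{eqn:double} and convexity, $\hel(A_{s'}F,A_{2s'}F)\le\sqrt\delta$ for $s'\le1$. Passing from $\sigma$ to $s$ and back, we get $\hel(A_\sigma F,\tau_sA_\sigma F)\le(2J+1)\sqrt\delta$. We also have
$$\langle\tau_s\psi,F\rangle\le\langle\tau_s(\psi^\epsilon),A_\sigma F\rangle,\qquad
\langle\tau_s(\psi^\epsilon),\tau_sA_\sigma F\rangle\le\langle\psi^{2\epsilon},F\rangle.$$
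So \eqref{eqn:hel} gives
\begin{equation}\label{eqn:onestep}
\langle\psi\circ u,F\rangle^{1/2}\le\langle\psi^{2\epsilon},F\rangle^{1/2}+O\big(\sqrt{M\delta}\log(1/\epsilon)\big).
\end{equation}
In general, write $n=u_1\cdots u_k$ with $k\ll1+|n|$ such elements. Each acts on $X$ with Lipschitz constant at most some fixed $L\ge2$. For a partial product $n'$ and any $\phi\ge0$ we therefore have $(\phi\circ n')^{2\epsilon'}\le\phi^{2L^k\epsilon'}\circ n'$. Remove $u_k,\dots,u_1$ in turn by \eqref{eqn:onestep}, used with $\epsilon'=\epsilon/(2kL^k)$. The total thickening is at most $\epsilon$, and the total error is $O(\sqrt{M\delta}\,k^2\log(1/\epsilon))$. Squaring finishes the proof.
\end{proof}

The second sense concerns unit scale and costs no logarithm. Fix $\kappa$ so large that $\|\Ad n\|^2(1+|n|)^4e^{-\kappa|n|}$ is integrable on $N$. Convolving $e^{-\kappa|n|}$ on the left with a smooth bump function, we get a smooth $w\asymp e^{-\kappa|n|}$ with $\int w=1$, each of whose iterated right invariant derivatives is $O(w)$. Put
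$$WF(x)=\int_Nw(n)F(nx)\,dn .$$
For $F\ge0$, and uniformly for $p$ in a compact subset of $N$, we have
\begin{equation}\label{eqn:harnack}
(WF)\circ p\asymp WF\asymp W(F\circ p).
\end{equation}

\begin{prop}\label{prop:fisher}
If $F$ is $\delta$-balanced, then $\cE(\sqrt{WF})\ll\delta$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the space of smooth functions on $N$ which, together with each of their iterated right invariant derivatives, are $O(\|\Ad n\|w(n))$. For $\varphi\in\mathcal S$ define
$$\|\varphi\|_w^2=\int_N\frac{\varphi^2}w\,dn<\infty,\qquad
[\varphi]^2=\int_X\frac{\big(\int_N\varphi(n)F(nx)\,dn\big)^2}{WF(x)}\,d\mu(x),$$
with $0/0=0$. Then $[\,\cdot\,]$ is a seminorm, and $[\varphi]\le\|\varphi\|_w$ by the Cauchy--Schwarz inequality.

Fix $Y\in\cY$, and put $P_s=A_s-A_s^*$ for $0<s\le1$. The function $\rho=(\sqrt{A_sF}-\sqrt{A_s^*F})^2$ has integral at most $\delta$, and $(P_sF)^2\le2(A_sF+A_s^*F)\rho$. By Cauchy--Schwarz and \eqref{eqn:harnack},
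\begin{align*}
\Big(\int_N P_s\varphi(n)F(nx)\,dn\Big)^2&=\Big(\int_N\varphi(n)(P_sF)(nx)\,dn\Big)^2\\
&\ll WF(x)\int_N\frac{\varphi(n)^2}{w(n)}\rho(nx)\,dn.
\end{align*}
Hence $[P_s\varphi]\ll\sqrt\delta\,\|\varphi\|_w$.

We have $YK_1=P_1$, and \eqref{eqn:double} gives $K_{2s}-K_s=\frac14P_s^2$. Since $K_s$ tends to the identity as $s\to0$, we obtain the expansion
$$Y\varphi=P_1\varphi-\frac14\sum_{j\ge1}P_{2^{-j}}^2Y\varphi,$$
convergent in $\|\cdot\|_w$. The operators $\tau_s$ with $|s|\le1$ are uniformly bounded in this norm, so $\|P_sY\varphi\|_w\ll s\|Y^2\varphi\|_w$. Summing over $j$ gives
\begin{equation}\label{eqn:Yphi}
[Y\varphi]\ll\sqrt\delta\,\big(\|\varphi\|_w+\|Y^2\varphi\|_w\big).
\end{equation}

Now let $U$ be one of the basis vectors of $\n$, and write $\Ad(n)U=\sum_ic_i(n)Y_i$. Then $U(WF)(x)=-\int\varphi_U(n)F(nx)\,dn$, where
$$\varphi_U(n)=\frac d{ds}\Big|_{s=0}w(n\exp sU)=\sum_ic_iY_iw=\sum_iY_i(c_iw).$$
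The last equality holds because left and right translations preserve $dn$, so that the fields $Y_i$ and $\sum c_iY_i$ are divergence free. Each $c_iw$ lies in $\mathcal S$. By \eqref{eqn:n}, each operator $Y_i$ is a linear combination of elements of $\cY$ and of products of two such elements. So $\varphi_U$ is a finite sum of terms $Y\varphi$, where $Y\in\cY$ and $\varphi\in\mathcal S$ do not depend on $F$. Along each $N$-orbit, $WF$ is either zero or smooth and positive. Thus $2\|U\sqrt{WF}\|_2=[\varphi_U]\ll\sqrt\delta$ by \eqref{eqn:Yphi}.
\end{proof}

For noncompact $X$ we need three known facts. Let $\bar G$ be the largest adjoint semisimple quotient of $G$ without compact factors. A bar denotes images in $\bar G$ or in its Lie algebra.
\begin{itemize}
\item[(F1)] $\bar\Gamma$ is a lattice in $\bar G$, and $X\to\bar X=\bar G/\bar\Gamma$ is a fibration with compact fibres \cite[Lemma~6.1]{BQ}.
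\item[(F2)] There is a neighbourhood of the identity in $\bar G$ in which every element of every conjugate of $\bar\Gamma$ is unipotent \cite[Corollary~11.18]{Rag}.
\item[(F3)] If $\Gamma'$ is an irreducible lattice in a connected adjoint semisimple group $G'$ without compact factors, then no simple factor of $G'$ has almost invariant vectors in $L^2_0(G'/\Gamma')$; see \cite[\S1]{KS}.
\end{itemize}

Given $x_0$, we describe the flow box through the hole by the function
$$b_r(x)=\frac1r\int_{-1}^11_{B(x_0,r)}(g_tx)\,dt.$$
The next lemma says that this box is thin in some direction, however far out in a cusp $x_0$ lies.

\begin{lem}\label{lem:thin}
For every $x_0\in X$ there is $Y\in\cY\setminus\{\pm Z\}$ such that
\begin{equation}\label{eqn:thin}
\int_{-2}^2b_r(\exp(sY)x)\,ds\ll r\qquad(x\in X,\ r>0).
\end{equation}
Consequently $V_r\ll r$. If $x_0$ lies in a compact set $\Omega$, then \eqref{eqn:thin} holds for every $Y\in\cY\setminus\{\pm Z\}$, with a constant depending on $\Omega$.
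\end{lem}

\begin{proof}
Fix a small $\epsilon>0$. Call $Y$ \emph{bad} if there are $r>0$ and $U\in\R Y+\R Z$ with $r/\epsilon<|U|\le\epsilon$ such that $\exp(U)B(x_0,r)$ meets $B(x_0,r)$.

For $z=(s,t)\in[-2,2]^2$ put $p(z)=g_t\exp(sY)$. Since $\R Y+\R Z$ is the Lie algebra of the affine group of the line, $p(z')p(z)^{-1}=\exp U$ with $U$ in this plane and $|U|\asymp|z-z'|$. So if $Y$ is not bad, the set $\{z:p(z)x\in B(x_0,r)\}$ is covered by $O_\epsilon(1)$ sets of diameter $O_\epsilon(r)$. Its area is then $O_\epsilon(r^2)$, which gives \eqref{eqn:thin}.

If $Y$ is bad, the stabilizer of $x_0$ contains an element $\gamma=h'\exp(U)h$ with $h,h'$ within $r$ of the identity. Then $\log\gamma=U+O(\epsilon|U|)$, so $\gamma$ is nontrivial and lies within $O(\epsilon)$ of the identity. This is impossible if $x_0\in\Omega$ and $\epsilon$ is small in terms of $\Omega$. This proves the last assertion, and also the first when $X$ is compact.

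Suppose that $X$ is not compact. Then $\bar G$ is nontrivial by (F1), and $\bar Z\neq0$ by ergodicity. Let $\mathsf k$ be the Killing form of $\bar\g$. There are $\lambda>0$ and unit vectors $Y_\pm\in\g_{\pm\lambda}$ with $\mathsf k(\bar Y_+,\bar Y_-)\ne0$. Moreover $\mathsf k(\bar Z,\bar Z)>0$ and $\mathsf k(\bar Y_\pm,\bar Y_\pm)=\mathsf k(\bar Y_\pm,\bar Z)=0$. Assume that both $Y_+$ and $Y_-$ are bad, with corresponding $U_\pm$ and $\gamma_\pm$, and write $U_\pm/|U_\pm|=a_\pm Y_\pm+\beta_\pm Z$. Then
$$\Ad\bar\gamma_\pm-1=|U_\pm|\big(\ad(a_\pm\bar Y_\pm+\beta_\pm\bar Z)+O(\epsilon)\big).$$
By (F2), the elements $\bar\gamma_i$ and $\bar\gamma_i\bar\gamma_j$ are unipotent for $i,j\in\{+,-\}$. Hence $\tr\big((\Ad\bar\gamma_i-1)(\Ad\bar\gamma_j-1)\big)=0$. For $i=j$ this gives $\beta_\pm^2=O(\epsilon)$, so $|a_\pm|$ is close to $1$. For $i\ne j$ it then gives $a_+a_-=O(\epsilon)$. This is a contradiction once $\epsilon$ is small, independently of $x_0$.

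Finally, invariance of $dn$ gives
$$V_r(x)\ll\int_{|n|\le C}\int_{-2}^2b_r(\exp(sY)nx)\,ds\,dn\ll r$$
for a suitable constant $C$.
\end{proof}

Elements of a bounded subset of $G$ act on $X$ with bounded Lipschitz constants. So we may fix $c_0\in(0,1/2)$ such that for all $Y\in\cY$ and $|s|\le2$,
\begin{equation}\label{eqn:thick}
(\tau_sb_r)^{c_0r}\le2\tau_sb_{2r},\qquad (V_r)^{c_0r}\le2V_{2r}.
\end{equation}
For the same $Y$ and $s$ and any density $F$, \eqref{eqn:harnack} gives
\begin{equation}\label{eqn:same}
\langle\tau_sb_r,WF\rangle\asymp r^{-1}\langle1_{B(x_0,r)},WF\rangle\asymp\langle V_r,WF\rangle.
\end{equation}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

We deduce Theorem~\ref{thm:A} from a bound on the rate of escape.

\begin{thm}\label{thm:escape}
There is $c>0$ such that for all $x_0\in X$, $0<r\le1/8$ and $T>0$, the set
$$S_T=\{x\in X:g_tx\notin B(x_0,4r)\text{ for }0\le t\le T+2\}$$
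satisfies $\mu(S_T)\le\exp(1-c\Lambda(x_0,r)T)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The map $g_t$ is $O(2^t)$-Lipschitz for $t\ge0$. So for a small constant $c_1$, the set $S_T$ contains the $c_1r2^{-T}$-neighbourhood of $E(x_0,8r)$. By Theorem~\ref{thm:escape}, every compact subset of $E(x_0,8r)$ therefore has upper box dimension at most $m-c\Lambda(x_0,r)/\log2$. Countably many such subsets cover $E(x_0,8r)$, so the same bound holds for its packing dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
We may assume that $\mu(S_T)>0$. Apply Lemma~\ref{lem:entropy} to $F_0=1_{g_1S_T}/\mu(S_T)$. We obtain a $\delta$-balanced density $F$ with
$$\delta\ll\frac{1-\log\mu(S_T)}T,\qquad\langle b_{4r},F\rangle=0.$$
It suffices to prove that $\Lambda(x_0,r)\ll\delta$. We use the test function $\sqrt{WF}$, which has norm $1$. By Proposition~\ref{prop:fisher}, it remains to show that
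\begin{equation}\label{eqn:potential}
\langle V_r,WF\rangle\ll\delta.
\end{equation}

Take $Y$ from Lemma~\ref{lem:thin}. We first enlarge the hole in the direction $Y$. Put $a_s=\langle K_sb_{2r},F\rangle$. By \eqref{eqn:double},
$$a_s=\langle A_sb_{2r},A_sF\rangle,\qquad a_{2s}=\big\langle A_sb_{2r},\tfrac14(2+\tau_s+\tau_{-s})A_sF\big\rangle.$$
For $s\le1$ the two densities here are at $\hel$-distance at most $\sqrt\delta$, and $A_sb_{2r}\ll r/s$ by \eqref{eqn:thin}. So \eqref{eqn:hel} gives
$$\sqrt{a_{2s}}\le\sqrt{a_s}+O\big(\sqrt{\delta r/s}\big).$$
If $s<c_0r$, then $K_sb_{2r}\le2b_{4r}$ by \eqref{eqn:thick}, so $a_s=0$. Summing the geometric series over the remaining dyadic $s$, we get $a_1\ll\delta$.

The function $\psi=K_1b_r$ is $O(r)$, so we can now afford a logarithmic loss. We have $\psi^{c_0r}\le2K_1b_{2r}$ by \eqref{eqn:thick}. Lemma~\ref{lem:move} therefore gives, for every $n\in N$,
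$$\langle\psi\circ n^{-1},F\rangle\ll a_1+r\log^2(1/r)(1+|n|)^4\delta\ll(1+|n|)^4\delta.$$
Integrating against $w$ yields $\langle\psi,WF\rangle\ll\delta$. By \eqref{eqn:same} this is \eqref{eqn:potential}.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

The theorem follows from two propositions. Only the first uses the algebraic hypothesis.

\begin{prop}\label{prop:compare}
Assume that $\g=[\g,\g]+\R Z$. There is $A>0$ such that if $\|f\|_2=1$, $0\le\psi\le M$ and $0<\epsilon<1/2$, then
$$\int\psi\,d\mu\le2\langle\psi^\epsilon,f^2\rangle+R,\qquad\langle\psi,f^2\rangle\le2\int\psi^\epsilon\,d\mu+R,$$
where $R\ll M\big(\log^A(1/\epsilon)\,\cE(f)+\epsilon^{2m}\big)$.
\end{prop}

\begin{prop}\label{prop:lower}
For every compact $\Omega\subset X$ there are $\eta,C>0$ with the following property. Let $x_0\in\Omega$, $0<r\le\eta$ and $\omega>0$, and suppose that
\begin{equation}\label{eqn:hyp}
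\langle V_{4r},f^2\rangle\le\eta\,\cE(f)+\omega\qquad\text{whenever }\|f\|_2=1.
\end{equation}
Then $\dim_HE(x_0,r)\ge m-C\omega$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $B(x_0,r)$ be embedded and small, so that $\int V_{r/2}\,d\mu\asymp r^{m-1}$. Apply the first inequality of Proposition~\ref{prop:compare} with $\psi=V_{r/2}$ and $\epsilon=c_0r/2$. By Lemma~\ref{lem:thin} and \eqref{eqn:thick},
$$r^{m-1}\ll\langle V_r,f^2\rangle+r\log^A(1/r)\,\cE(f)+r^{2m}.$$
So $\Lambda(x_0,r)\gg r^{m-1}$ for $r$ below a threshold independent of $x_0$, and Theorem~\ref{thm:A} gives the upper bound for such $r$. It extends to the remaining $r$, because $E(x_0,r)$ decreases in $r$ and the radii of embedded balls are bounded, $G$ being noncompact.

The second inequality, with $\psi=V_{4r}$, similarly gives
$$\langle V_{4r},f^2\rangle\ll r\log^A(1/r)\,\cE(f)+r^{m-1}.$$
For small $r$, Proposition~\ref{prop:lower} then gives the lower bound.
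\end{proof}

The proof of Proposition~\ref{prop:compare} needs two lemmas. Note that every $N$-orbit in $X$ is dense: one of them is dense by ergodicity, and $G$ permutes them transitively.

\begin{lem}\label{lem:poincare}
For every nonempty open $O\subset X$ and every $f\in L^2(X)$,
$$\|f\|_2\ll_O\cE(f)^{1/2}+\|f\|_{L^2(O)}.$$
\end{lem}

\begin{proof}
A compact set $\Omega$ is covered by finitely many sets $nO$ with $n\in N$. So \eqref{eqn:path} gives the required bound for $\|f\|_{L^2(\Omega)}$, and we may assume that $X$ is not compact.

The space $\bar X$ is finitely covered by a product $\prod G_i/\Gamma_i$ of irreducible quotients, and it maps onto a quotient of each $G_i$ by a lattice. By ergodicity, the normal subgroup $\bar N$ contains a simple factor of each $G_i$. Applying (F3) in each variable, we see that $N$ has no almost invariant vectors in $L^2_0(\bar X)$.

Let $\bar f(\bar x)$ be the $L^2$ norm of $f$ on the fibre over $\bar x$, with its probability measure. Then $\|\bar f\|_2=\|f\|_2$ and $\|\bar f\circ n-\bar f\|_2\le\|f\circ n-f\|_2$. Hence $\|\bar f-a\|_2\ll\cE(f)^{1/2}$, where $a=\int\bar f$. Let $\Omega$ be the preimage of a closed ball in $\bar X$; it is compact by (F1). Then $a\ll\|f\|_{L^2(\Omega)}+\cE(f)^{1/2}$, and the lemma follows.
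\end{proof}

Lemma~\ref{lem:poincare} also shows that $\Lambda(x_0,r)$ is always positive. The next lemma is the Solovay--Kitaev theorem \cite{Kit}, which Kuperberg \cite{Kup} proved for perfect groups; Dolgopyat \cite{Dol} used a similar argument for compact group extensions. We include the proof because we need to control initial subwords.

\begin{lem}\label{lem:SK}
Let $Q$ be a connected Lie group with perfect Lie algebra and a left invariant Riemannian metric, and put $|q|=d(q,e)$. Every dense subgroup of $Q$ has a finite symmetric subset $\mathcal A$ with the following property, for some $A'>0$. If $|q|\le1$ and $0<\epsilon<1/2$, then $q$ is within $\epsilon$ of a word in $\mathcal A$ of length $O(\log^{A'}(1/\epsilon))$, all of whose initial subwords $v$ satisfy $|v|\le2$.
\end{lem}

\begin{proof}
Choose a basis of the Lie algebra of the form $[U_i,U_i']$, $1\le i\le k$. Let $t$ be small and $|p|\le t$. Write $\log p=\sum c_i[U_i,U_i']$, and put $a_i=\exp(\operatorname{sgn}(c_i)|c_i|^{1/2}U_i)$ and $a_i'=\exp(|c_i|^{1/2}U_i')$. These elements have norm $O(\sqrt t)$. If $v_i,v_i'$ are within $t$ of $a_i,a_i'$, the Campbell--Hausdorff formula shows that the product of commutators $\prod_i[v_i,v_i']$ is within $O(t^{3/2})$ of $p$.

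Fix a small $t_0$, let $t_{j+1}=t_j^{4/3}$, and let $\mathcal A$ be $t_0$-dense in the unit ball. Put $\rho_0=t_0$ and $\rho_{j+1}=\rho_j+C\sqrt{t_j}$, with $C$ large and independent of $t_0$. We claim that every $q$ with $|q|\le1$ is within $t_j$ of a word of length at most $(4k+1)^j$ whose initial subwords have norm at most $|q|+\rho_j$.

This is clear for $j=0$. Suppose it holds for $j$. Let $v$ be the word for $q$, put $p=v^{-1}q$, and let $v_i,v_i'$ be the words for the resulting $a_i,a_i'$. Then $v\prod_i[v_i,v_i']$ is within $t_{j+1}$ of $q$. As a group element, an initial subword of $v_i^{-1}$ equals $v_i^{-1}$ times an initial subword of $v_i$. So each new initial subword is a product of $v$, at most $4k$ elements of norm $O(\sqrt{t_j})$, and an initial subword of some $v_i$ or $v_i'$. Its norm is at most $|q|+\rho_j+O(\sqrt{t_j})$, which proves the claim.

For small $t_0$ we have $\rho_j\le1$ for all $j$. It remains to take the least $j$ with $t_j\le\epsilon$.
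\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $\nabla$ denote the full gradient on $X$. We first show that for all $f\in L^2(X)$ with $\nabla f\in L^2$,
\begin{equation}\label{eqn:weak}
\Big\|f-\int f\,d\mu\Big\|_2\ll\log^{A'}(1/\epsilon)\,\cE(f)^{1/2}+\epsilon\|\nabla f\|_2 .
\end{equation}
For this we may replace $G$ by its universal cover. Then $N$ is closed, $Q=G/N$ has perfect Lie algebra, and the image of $\Gamma$ in $Q$ is dense. Scale the metric of $Q$ so that $G\to Q$ has a smooth section $\sigma$ over $\{|q|<4\}$, and take $\mathcal A$ in the image of $\Gamma$ as in Lemma~\ref{lem:SK}.

Let $\phi(q)$ be the mean of $f(n\sigma(q)\Gamma)$ over $|n|\le1$. Then $\|\nabla\phi\|_{L^2(|q|\le3)}\ll\|\nabla f\|_2$. On compact sets, the map $(n,q)\mapsto n\sigma(q)\Gamma$ sends $dn\,dq$ to a measure bounded by a multiple of $\mu$. So \eqref{eqn:path} gives, for every compact $L\subset N$,
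\begin{equation}\label{eqn:plaque}
\int_{|q|\le3}\int_L|f(n\sigma(q)\Gamma)-\phi(q)|^2\,dn\,dq\ll_L\cE(f).
\end{equation}
Let $a\in\mathcal A$ be the image of $\gamma\in\Gamma$. If $|q|,|qa|\le3$, then $\sigma(q)\gamma=n_q\sigma(qa)$ with $n_q$ in a fixed compact subset of $N$. Thus $\phi(q)$ is the mean of $f(nn_q\sigma(qa)\Gamma)$ over $|n|\le1$, and \eqref{eqn:plaque} gives
$$\int_{|q|,|qa|\le3}|\phi(qa)-\phi(q)|^2\,dq\ll\cE(f).$$
Given $|p|\le1$, apply this estimate to each letter of the word that approximates $p$, and use the bound on $\nabla\phi$ for the remaining distance $\epsilon$. We find that $\|\phi(\cdot\,p)-\phi\|_{L^2(|q|\le1/2)}$ is at most a constant times the right side of \eqref{eqn:weak}. Averaging over $p$ gives the same bound for $\|\phi-\phi_0\|_{L^2(|q|\le1/2)}$, where $\phi_0$ is the mean of $\phi$ on this ball. By \eqref{eqn:plaque} it also holds for $\|f-\phi_0\|_{L^2(O)}$, where $O=\{n\sigma(q)\Gamma:|n|<1,\ |q|<1/2\}$. Lemma~\ref{lem:poincare}, applied to $f-\phi_0$, now gives \eqref{eqn:weak}.

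Next let $\|f\|_2=1$ and $\cE(f)<\infty$. Choose a smooth $\chi$ supported in the $\epsilon$-ball about the identity of $G$, with $\int\chi^2=1$ and $\int|\nabla\chi|^2\ll\epsilon^{-2}$. Put
$$f_1(x)=\Big(\int_G\chi(g)^2f(gx)^2\,dg\Big)^{1/2}.$$
Then $\|f_1\|_2=1$. By the triangle inequality, $|f_1(hx)-f_1(x)|^2$ is bounded by each of
$$\int(\chi(gh^{-1})-\chi(g))^2f(gx)^2\,dg,\qquad\int\chi(g)^2(f(ghx)-f(gx))^2\,dg.$$
The first bound gives $\|\nabla f_1\|_2\ll1/\epsilon$. The second gives $\cE(f_1)\ll\cE(f)$, since $N$ is normal. As $f_1\ge0$, we have $\|f_1-1\|_2\le2\|f_1-\int f_1\|_2$. So \eqref{eqn:weak}, with $\epsilon^{m+1}$ in place of $\epsilon$, yields
$$\|f_1-1\|_2^2\ll\log^{2A'}(1/\epsilon)\,\cE(f)+\epsilon^{2m}.$$
Finally, $\langle\psi,f_1^2\rangle\le\langle\psi^\epsilon,f^2\rangle$ and $\langle\psi,f^2\rangle\le\langle\psi^\epsilon,f_1^2\rangle$. Both assertions follow by comparing $f_1^2$ with $1$ as in \eqref{eqn:hel}.
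\end{proof}

The construction in the next proof is in the spirit of Peres and Schlag \cite{PS}, with a potential of Erd\H os--Selfridge type.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Constants may depend on $\Omega$. Fix a unit vector $Y\in\g_{\log2}$ and put $u_s=\exp(sY)$, so that $g_tu_s=u_{2^ts}g_t$. Let
$$\psi(x)=\int_{-2}^2b_{2r}(u_sx)\,ds,\qquad\Psi_k(x)=\int_0^k\psi(g_tx)\,dt.$$
By Lemma~\ref{lem:thin}, $\psi\ll r$.

\emph{Step 1: a measure on surviving orbits.}
Fix $x\in X$, and choose $J$ with $2^{-J}\le r/4<2^{1-J}$. Let $\mathbb E_k$ denote conditional expectation on $[0,1)$ with respect to the dyadic intervals of length $2^{-k}$. Let $\mathcal B_j$ be the union of those dyadic intervals of length $2^{-j-J}$ that contain a point $s$ with $g_tu_sx\in B(x_0,r)$ for some $t\in[j,j+1]$.

If $s\in\mathcal B_j$, the orbit of $u_sx$ meets $B(x_0,3r/2)$ during $[j,j+1]$. So $b_{2r}(g_tu_sx)\gg1$ for all $t\in[j,j+1]$. Integrating over an interval of length $2^{-j}$, we see that $p_j:=\mathbb E_j1_{\mathcal B_j}$ satisfies $p_j(s)\ll\psi(g_tu_sx)$ for all $s$ and all such $t$. Hence, for a constant $C_1$,
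\begin{equation}\label{eqn:sigma}
\Phi_k(s):=\sum_{j<k}p_j(s)\le C_1\Psi_k(u_sx).
\end{equation}
Also $p_j\ll r$, so $3p_j\le1/(J+1)$ if $\eta$ is small.

Put $\theta=1+1/J$ and
$$\Delta_k=\sum_{0\le j<k}\theta^{\max(j+J-k,0)}\,\mathbb E_k1_{\mathcal B_j},\qquad h_k=\max(1-\Delta_k,0).$$
The terms with $j+J\le k$ take only the values $0$ and $1$, so they vanish where $h_k>0$. On that set, therefore, $\mathbb E_k\Delta_{k+1}=\Delta_k/\theta+\theta^{J-1}p_k$, and
$$\mathbb E_kh_{k+1}\ge1-\Delta_k+\frac{\Delta_k}{J+1}-3p_k\ge(1-3p_k)h_k.$$
Starting from $[0,1)$, where $h_0=1$, divide the mass of each interval of length $2^{-k}$ between its two halves in proportion to $h_{k+1}$. Only intervals with $h_k>0$ receive mass, and the density at stage $k$ is
\begin{equation}\label{eqn:density}
\prod_{j<k}\frac{h_{j+1}}{\mathbb E_jh_{j+1}}\le\prod_{j<k}(1-3p_j)^{-1}\le e^{6\Phi_k}.
\end{equation}
Since $\Phi_k\ll rk$, the limit is a probability measure $\nu_x$ without atoms. It gives no mass to any $\mathcal B_j$, so $u_sx\in E(x_0,r)$ for $\nu_x$-almost every $s$.

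\emph{Step 2: an exponential moment.}
Let $\beta=7C_1$ and $I_k=\int e^{\beta\Psi_k}d\mu$. Apply Lemma~\ref{lem:entropy} with $F_0=e^{\beta\Psi_k}/I_k$ and $T=k$. We get a $\delta$-balanced density $F$ with
$$k\delta\ll1+\Ent F_0,\qquad\log I_k=\beta k\langle\psi,F\rangle-\Ent F_0.$$
For $|n|\le1$, apply Lemma~\ref{lem:move} to the function $\psi\circ n^{-1}$, with $\epsilon$ a small multiple of $r$. This gives
$$\langle\psi,F\rangle\ll\langle\psi^{c_0r},F\circ n\rangle+r\log^2(1/r)\delta.$$
Average over $|n|\le1$ and use \eqref{eqn:thick} and \eqref{eqn:same}. Then use \eqref{eqn:hyp} with $f=\sqrt{WF}$, together with Proposition~\ref{prop:fisher}. We obtain
$$\langle\psi,F\rangle\ll\langle V_{4r},WF\rangle+r\log^2(1/r)\delta\ll\omega+\big(\eta+r\log^2(1/r)\big)\delta.$$
If $\eta$ is small, it follows that $\log I_k\le1+C_2\omega k$ for a constant $C_2$.

\emph{Step 3: dimension.}
Put $C_3=C_2+1$. By Step 2 and Fubini's theorem, $\mu$-almost every $x$ satisfies
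$$\sum_ke^{-C_3\omega k}\int_0^1e^{\beta\Psi_k(u_sx)}\,ds<\infty.$$
By \eqref{eqn:density} and \eqref{eqn:sigma}, the integral here is at least $\int e^{\Phi_k}d\nu_x$. So for $\nu_x$-almost every $s$ we have $\Phi_k(s)\le C_3\omega k$ for all large $k$. The dyadic interval of length $2^{-k}$ containing $s$ then has mass at most $2^{-k}e^{6C_3\omega k}$. By the mass distribution principle,
$$\dim_H\{s:u_sx\in E(x_0,r)\}\ge1-C\omega\qquad\text{for almost every }x.$$
By Marstrand's slicing theorem (see \cite{KMa}), the set of pairs $(x,s)$ with $u_sx\in E(x_0,r)$ has Hausdorff dimension at least $m+1-C\omega$. The diffeomorphism $(x,s)\mapsto(u_sx,s)$ maps this set onto $E(x_0,r)\times\R$, which has dimension $\dim_HE(x_0,r)+1$.
\end{proof}

\begin{remark}\label{rem:EM}
Let $X$ be compact and let $H$ be the unstable subgroup of $g_1$. Property (EM) of \cite{Kad} provides $\lambda,\ell,k>0$ and a smooth bump function $\xi$ on $H$ such that
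$$\Big|\int_H\xi(h)\psi(g_thx)\,dh-\int\psi\,d\mu\Big|\ll\|\psi\|_{C^\ell}^{k+1}e^{-\lambda t}$$
for all $x\in X$, $t\ge0$ and smooth $\psi$. A function invariant under the flow is $H$-invariant by Mautner's lemma, so this estimate forces it to be constant. Thus the flow is ergodic.

Taking bump functions for $\psi$, we also see that $g_t(\operatorname{supp}\xi)\Gamma$ is $e^{-ct}$-dense in $X$ for some $c>0$ and all large $t$. Suppose that $\g\ne[\g,\g]$. After passing to the universal cover, there is a nonzero homomorphism $\chi:G\to\R$, and it vanishes on $H$. For every $g$ in the unit ball of $G$ there are $h\in\operatorname{supp}\xi$ and $\gamma\in\Gamma$ with $d(g_th\gamma,g)\le e^{-ct}$. Since $\Gamma$ is cocompact, $\gamma$ has word length $O(t)$. Moreover $\chi(\gamma)=\chi(g)-\chi(g_t)+O(e^{-ct})$. So $\chi$ takes $\gg e^{ct}$ values on words of length $O(t)$. This is impossible, because the finitely generated abelian group $\chi(\Gamma)$ has polynomial growth. Hence $\g=[\g,\g]$.
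\end{remark}

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

In the setting \eqref{eqn:example} we have $N=S$. Let $\hat\Sigma$ be the infinite cyclic cover of $\Sigma$ defined by $\iota$. It is a chain of copies $\Sigma_j$, $j\in\Z$, of $\Sigma$ cut along the chosen geodesic. Its unit tangent bundle is $M=S/\ker\iota$. Let $\pi$ be the deck transformation of $M$ corresponding to $\iota=1$, and number the copies so that it takes $\Sigma_j$ to $\Sigma_{j+1}$. Then $X$ is the quotient of $M\times\T^d$ by $(y,\theta)\mapsto(\pi y,\theta+\alpha)$, and $g_t$ is the geodesic flow in the first coordinate. We represent $x_0$ by $(y_0,\theta_0)$ with $y_0$ lying over $\Sigma_0$.

An $S$-invariant probability measure on $X$ lifts to the product of the Haar measure of $M$ and a measure on $\T^d$ invariant under translation by $\alpha$. It therefore equals $\mu$. In particular $S$ acts ergodically, and the flow is mixing by the Howe--Moore theorem. By \cite[Theorems~7.6 and~7.9]{EL}, applied to $g_1$ and $g_{-1}$, an invariant probability measure has maximal entropy exactly when it is invariant under both horospherical subgroups. These generate $S$, so $\mu$ is the only such measure.

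\begin{prop}\label{prop:torus}
For small $r$ and $\|f\|_2=1$,
\begin{align}
1&\ll r^{-d-2}\langle V_r,f^2\rangle+D(r/4)^2\cE(f),\label{eqn:t1}\\
\langle V_r,f^2\rangle&\ll r^{d+2}+\big(r^2+r^{d+2}D(r)^2\big)\cE(f).\label{eqn:t2}
\end{align}
\end{prop}

\begin{proof}
Lift $f$ to $M\times\T^d$. Let $a(\theta)$ be the mean of $f(\cdot,\theta)$ on $O=B(y_0,1/2)\subset M$. It is also the mean of $f(\cdot,\theta+\alpha)$ on $\pi O$. Fix a bounded connected smooth domain $\Omega\subset M$ containing the $2$-neighbourhood of the part of $M$ over $\Sigma_0\cup\Sigma_1$. The Poincar\'e inequality on $\Omega$ gives $\int_{\Omega\times\T^d}|f-a|^2\ll\cE(f)$. Hence
\begin{equation}\label{eqn:a}
\|a\|_2^2\ll1\ll\|a\|_2^2+\cE(f),\qquad\|a(\cdot+\alpha)-a\|_2^2\ll\cE(f).
\end{equation}
Since $\dim N=3$, we have $V_r\ll r^2$ everywhere and $V_r\gg r^2$ on $O\times B(\theta_0,r/2)$. Also $V_r$ vanishes outside the image of $\Omega\times B(\theta_0,r)$ in $X$. Thus
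\begin{equation}\label{eqn:Va}
r^2\int_{B(\theta_0,r/2)}a^2\ll\langle V_r,f^2\rangle\ll r^2\int_{B(\theta_0,r)}a^2+r^2\cE(f).
\end{equation}

Let $\rho$ be small and $D=D(\rho)$. Any ball of radius $\rho$ can be moved into any ball of radius $2\rho$ by adding $i\alpha$ for some $1\le i\le D$. By averaging, some ball of radius $\rho$ contains $\gg\rho^dD$ of the points $j\alpha$ with $1\le j\le D$. So every ball of radius $2\rho$ contains $\gg\rho^dD$ of those with $1\le j\le2D$. Similarly, if a ball of radius $\rho$ contains $k$ of those with $j\le2D$, then every ball of radius $2\rho$ contains at least $k$ of those with $j\le3D$. Averaging then gives $k\ll\rho^dD$.

For $1\le j\le2D$ we have
$$|a(\theta+j\alpha)-a(\theta)|^2\le R(\theta):=2D\sum_{0\le i<2D}|a(\theta+(i+1)\alpha)-a(\theta+i\alpha)|^2,$$
and $\int R\ll D^2\cE(f)$ by \eqref{eqn:a}. The two counts therefore give
\begin{gather*}
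a(\theta)^2\ll\frac1{\rho^dD}\sum_{j=1}^{2D}(1_{B(\theta_0,2\rho)}a^2)(\theta+j\alpha)+R(\theta),\\
\frac1{\rho^dD}\sum_{j=1}^{2D}(1_{B(\theta_0,\rho)}a^2)(\theta+j\alpha)\ll a(\theta)^2+R(\theta).
\end{gather*}
Integrate over $\theta$, with $\rho=r/4$ in the first line and $\rho=r$ in the second. Together with \eqref{eqn:a} and \eqref{eqn:Va}, this gives \eqref{eqn:t1} and \eqref{eqn:t2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Recall that $m-1=d+2$. By \eqref{eqn:t1}, $\Lambda(x_0,r)\gg\min\{r^{d+2},D(r/4)^{-2}\}$. So the left inequality follows from Theorem~\ref{thm:A}.

For the right inequality put $D=D(4r)$. If $r^{d+2}D^2$ is below a small constant, then \eqref{eqn:t2} and Proposition~\ref{prop:lower} show that the codimension is $O(r^{d+2})$. Otherwise $D^{-2}\ll r^{d+2}$. So it remains to show that the codimension is always $O(D^{-2})$.

By minimality of $D$, some ball $B(\theta_1,4r)$ contains none of the points $\theta_0+j\alpha$ with $1\le j<D$. Let $\Sigma'=\bigcup_{k\le j\le D-k}\Sigma_j$, where the constant $k$ is so large that vectors over $\Sigma'$ are at distance at least $1$ from $\pi^jy_0$ for $j\le0$ and for $j\ge D$. The lifts of $x_0$ are the points $(\pi^jy_0,\theta_0+j\alpha)$. Hence $(y,\theta)$ represents a point of $E(x_0,r)$ whenever $\theta\in B(\theta_1,3r)$ and the geodesic ray of $y$ stays in $\Sigma'$.

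The surface $\Sigma'$ is compact with geodesic boundary. It is the convex core of the complete surface obtained by attaching two funnels. Let $\lambda_0$ be the bottom of the spectrum of the Laplacian on that surface, and let $s$ be the Hausdorff dimension of its limit set. The test function equal to the distance from $\partial\Sigma'$ on $\Sigma'$, and to zero elsewhere, has energy $\asymp D$ and squared norm $\asymp D^3$. So $\lambda_0\ll D^{-2}$. By the theorem of Patterson and Sullivan \cite{Pat,Sul}, a convex cocompact surface with $\lambda_0<1/4$ has $s>1/2$ and $\lambda_0=s(1-s)$. Since $D\to\infty$ as $r\to0$, we get $1-s\ll D^{-2}$.

A ray from a point of the convex hull of the limit set to a limit point stays in the convex hull. So the admissible vectors $y$ form a set of dimension at least $2+s$. Therefore $\dim_HE(x_0,r)\ge2+s+d=m-O(D^{-2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:false}]
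Embedded balls have measure $\asymp r^m$, so the first assertion follows from Theorem~\ref{thm:C}. Comparing volumes gives $D(r)\gg r^{-d}$. The codimension is therefore $O(r^{2d})$, and $2d\ge m+1$ when $d\ge4$.

Finally let $d=1$, and let $\|\cdot\|$ denote the distance to $\Z$. The points $j\alpha$ with $j\le1/(4\|q\alpha\|)$ miss the ball of radius $1/(4q)$ about $1/(2q)$. So for $r=1/(16q)$ the codimension is $O(\|q\alpha\|^2)$. It suffices to take an irrational $\alpha$ with $\|q\alpha\|^2<\omega(1/(16q))/q$ for infinitely many $q$, and such $\alpha$ form a residual set.
\end{proof}

\begin{thebibliography}{EKP}

\bibitem[BQ]{BQ} Y.~Benoist and J.-F.~Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012).

\bibitem[BK]{BK} R.~Broderick and D.~Kleinbock, \emph{Dimension estimates for sets of uniformly badly approximable systems of linear forms}, Int. J. Number Theory \textbf{11} (2015).

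\bibitem[Dol]{Dol} D.~Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002).

\bibitem[DV]{DV} M.~Donsker and S.~R.~S.~Varadhan, \emph{On a variational formula for the principal eigenvalue for operators with maximum principle}, Proc. Nat. Acad. Sci. U.S.A. \textbf{72} (1975).

\bibitem[EKP]{EKP} M.~Einsiedler, S.~Kadyrov and A.~Pohl, \emph{Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. \textbf{210} (2015).

\bibitem[EL]{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in: Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. \textbf{10}, 2010.

\bibitem[FP]{FP} A.~Ferguson and M.~Pollicott, \emph{Escape rates for Gibbs measures}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem[GRS]{GRS} S.~Galatolo, J.~Rousseau and B.~Saussol, \emph{Skew products, quantitative recurrence, shrinking targets and decay of correlations}, Ergodic Theory Dynam. Systems \textbf{35} (2015).

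\bibitem[Kad]{Kad} S.~Kadyrov, \emph{Exceptional sets in homogeneous spaces and Hausdorff dimension}, Dyn. Syst. \textbf{30} (2015); arXiv:1411.0803.

\bibitem[KS]{KS} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$}, J. Eur. Math. Soc. \textbf{11} (2009).

\bibitem[Kit]{Kit} A.~Kitaev, \emph{Quantum computations: algorithms and error correction}, Russian Math. Surveys \textbf{52} (1997).

\bibitem[KMa]{KMa} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser.~2 \textbf{171} (1996).

\bibitem[KM1]{KM1} D.~Kleinbock and S.~Mirzadeh, \emph{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, Math. Z. \textbf{295} (2020); arXiv:1710.04898.

\bibitem[KM2]{KM2} D.~Kleinbock and S.~Mirzadeh, \emph{On the dimension drop conjecture for diagonal flows on the space of lattices}, Adv. Math. \textbf{425} (2023); arXiv:2010.14065.

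\bibitem[KM3]{KM3} D.~Kleinbock and S.~Mirzadeh, \emph{Dimension drop for diagonalizable flows on homogeneous spaces}, J. Mod. Dyn. \textbf{20} (2024); arXiv:2207.13155.

\bibitem[Kup]{Kup} G.~Kuperberg, \emph{How hard is it to approximate the Jones polynomial?}, Theory Comput. \textbf{11} (2015).

\bibitem[Pat]{Pat} S.~J.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976).

\bibitem[PS]{PS} Y.~Peres and W.~Schlag, \emph{Two Erd\H os problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. \textbf{42} (2010).

\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[R\"uh]{Ruh} R.~R\"uhr, \emph{Effectivity of uniqueness of the maximal entropy measure on $p$-adic homogeneous spaces}, Ergodic Theory Dynam. Systems \textbf{36} (2016).

\bibitem[Sim]{Sim} D.~Simmons, \emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem}, Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018).

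\bibitem[Sul]{Sul} D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987).

\end{thebibliography}

\end{document}
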